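\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\def\E{\mathbb{E}}
\def\X{\mathcal{X}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}
\def\tp{\tilde p}
\def\TV{d_{\mathrm{TV}}}
\def\KL{\mathrm{KL}}
\def\Var{\mathrm{Var}}
\def\psum{\sideset{}{'}\sum}

\title{A Nearly Optimal Algorithm for Identity Testing under the Subcube Conditioning Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study identity testing of high-dimensional distributions with subcube conditioning. A tester may fix any set of coordinates and sample the others from an unknown distribution. It must decide whether this distribution equals a given reference or is $\eps$-far from it in total variation. For every reference on $\Sigma_1\times\cdots\times\Sigma_n$, we give a tester that makes $\tilde O(\sqrt N/\eps^2)$ queries in two rounds, where $N=\sum_i|\Sigma_i|$. This matches the lower bound up to polylog factors. On $\{0,1\}^n$, the previous bound for a general reference was $\tilde O(n/\eps^2)$, so our result shows that no reference is substantially harder than the uniform one. On $[m]^n$, it also determines the dependence on $m$, which was open even for the uniform reference.
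\end{abstract}

\section{Introduction}

Deciding whether data follow a prescribed distribution is a basic task in statistics. When the data have $n$ coordinates, this takes exponentially many independent samples in the worst case \cite{Pan08,VV17}. Many sources, however, can be asked to complete a partial assignment. For example, to check that a sampler for a spin system is correct, one can pin some of the spins and run the sampler on the rest. Such access is called \emph{subcube conditioning} \cite{CRS15,BC18}, and it makes the number of queries polynomial in $n$.

The right polynomial has remained open. Testing against the uniform distribution on $\{0,1\}^n$ takes $\tilde\Theta(\sqrt n/\eps^2)$ queries \cite{CCKLW21}. For an arbitrary reference, the best upper bound known to us is $\tilde O(n/\eps^2)$ \cite{BCSV23,AFL24}. We close this gap, and improve on earlier work in three respects:
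\begin{enumerate}
\item We obtain $\tilde O(\sqrt n/\eps^2)$ queries for every reference on $\{0,1\}^n$. The reference may have arbitrary correlations and arbitrarily small conditional probabilities.
\item We obtain the optimal dependence on the alphabets. On $[m]^n$ our bound is $\tilde O(\sqrt{nm}/\eps^2)$, while the known uniformity tester makes $\tilde O(\mathrm{poly}(m)\sqrt n/\eps^2)$ queries \cite{CM24}.
\item Our tester needs little adaptivity. It draws one batch of ordinary samples and then makes all of its conditional queries at once.
\end{enumerate}

\subsection{Model}

Let $\X=\Sigma_1\times\cdots\times\Sigma_n$, where the alphabets are finite and $|\Sigma_i|\ge2$. Put $N=\sum_i|\Sigma_i|$. A \emph{subcube} $\rho\subseteq\X$ fixes the values of some coordinates and leaves the others free. There is an unknown distribution $p$ on $\X$, and a query to $\rho$ returns an independent point $y\in\rho$ with
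\[
\Pr[y\mid\rho]=\frac{p(y)}{\sum_{z\in\rho}p(z)}.
\]
This is the multinomial logit (MNL) model in which the items are the points of $\X$ and only subcubes may be offered for comparison. Our tester only queries subcubes that contain an earlier sample, apart from $\X$ itself. Hence no convention is needed for $p(\rho)=0$.

\begin{definition}[Identity Tester]
Let $q^*$ be a known distribution on $\X$ and let $\eps\in(0,1)$. An identity tester for $(q^*,\eps)$ accepts with probability at least $2/3$ if $p=q^*$, and rejects with probability at least $2/3$ if $\TV(p,q^*)\ge\eps$.
\end{definition}

We count queries only. Computations involving $q^*$ are free.

\subsection{Main results}

\begin{theorem}\label{thm:upper}
For every distribution $q^*$ on $\X$ and every $\eps\in(0,1)$, there is a two-round identity tester for $(q^*,\eps)$ that makes
\[
O\Bigl(\frac{\sqrt N}{\eps^2}\log^7\frac N\eps\Bigr)
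\]
subcube queries.
\end{theorem}

The matching lower bound comes from product distributions. It is known for equal alphabets \cite{CDKS17,DDK18,BGKV21}. We include the standard argument in order to cover unequal alphabets too.

\begin{theorem}\label{thm:lower}
If $q^*$ is uniform on $\X$ and $\eps\le1/12$, then every identity tester for $(q^*,\eps)$, with any number of rounds, makes $\Omega(\sqrt N/\eps^2)$ subcube queries.
\end{theorem}

Together, the two theorems have the following consequences:
\begin{enumerate}
\item The worst-case query complexity of identity testing is $\tilde\Theta(\sqrt N/\eps^2)$, where $\tilde\Theta$ hides polylog factors of $N/\eps$.
\item Up to these factors, testing an arbitrary distribution with subcube queries costs no more than testing a product distribution with ordinary samples.
\end{enumerate}

\subsection{Proof overview}

\subsubsection{Algorithm}

Our approach resembles the path argument that Chen, Li and Mao \cite{CLM18} use for ranking under the MNL model. They join two items by a short monotone path in a random graph. Ratios of weights multiply along the path, so a gap between its ends must appear on some link, where repeated queries can detect it.

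Our path is a random decreasing chain of subcubes from $\X$ to a sample $x$. The ratio $p(x)/q^*(x)$ is the product of $n$ ratios of conditional marginals along this chain. Testing one link at a time leads to a bound linear in $n$. But a query to $\rho$ gives information about all links that leave $\rho$, and we test them together by counting collisions. There are three difficulties.
\begin{enumerate}
\item The discrepancy may be visible only on a very short stretch of the path. Think of a reference supported on a random code, where nothing can be seen until few codewords remain. We therefore query a subcube at a rate that grows with the correlations of the reference inside it. These correlations have expected total $\tilde O(N)$ along a path, which bounds the cost.

\item The collision statistic may be spoiled by correlations of $p$, which the tester does not know. To control them, we follow the sum of the KL divergences between the marginals of the two distributions. Correlations of $p$ that the reference does not explain push this potential up. The potential is zero at the end of the path, so it must come down again. We show that its decrease can be charged to queries that lead to rejection.

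\item The potential undercounts correlations between rare symbols. When such a correlation makes a symbol of $x$ much likelier under $p$, the symbol usually stays likely until the reference catches up. The tester can locate that moment from the reference alone, and it checks the frequency of the symbol there.
\end{enumerate}

\subsubsection{Lower bound}

We perturb the marginals of the uniform distribution with random signs. The result is a product distribution, for which a subcube query is no better than an ordinary sample. A second moment computation finishes the proof.

\subsection{Related Works}

With ordinary samples, identity testing on a domain of size $D$ takes $\Theta(\sqrt D/\eps^2)$ samples \cite{Pan08,VV17}. Goldreich \cite{Gol16} reduced it to uniformity testing, but the reduction does not preserve subcubes. Conditional sampling was introduced by Chakraborty et al.\ \cite{CFGM13} and Canonne et al.\ \cite{CRS15}. See Chierichetti et al.\ \cite{CGK26} for its relation to MNL models.

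Bhattacharyya and Chakraborty \cite{BC18} gave an identity tester with $\tilde O(n^2/\eps^2)$ subcube queries. Blanca et al.\ \cite{BCSV23} obtained a nearly linear dependence on $n$ for testing in KL divergence, under mild conditions on the reference. Adar et al.\ \cite{AFL24} obtained $\tilde O(n/\eps^2)$ on $\{0,1\}^n$, even when both distributions are unknown. Our tester uses its knowledge of the reference, and we do not improve the bound for that harder problem.

The closest work is the uniformity tester of Canonne et al.\ \cite{CCKLW21}, which introduced the use of mean tests on random restrictions. It was extended to juntas by Chen et al.\ \cite{CJLW21} and to hypergrids by Chen and Marcussen \cite{CM24}. These analyses rest on versions of Pisier's inequality for the uniform measure. Our potential argument takes the place of that inequality and works for any reference.

Finally, we use several familiar tools. Lemma \ref{lem:budget} is a variant of the pinning lemma \cite{Mon08,RT12}, and our paths are the coordinate-by-coordinate localization of \cite{CE22}. The collision statistic is of the $\chi^2$ type used in \cite{ADK15,CDKS17}. Dividing a budget among dyadic sample sizes goes back to Levin \cite{Lev87}. The lower bounds of \cite{CLM18} also follow the drift of a sum of log-likelihood ratios, with one term for each item.

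\section{Algorithm}\label{sec:ub}

We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. Let $\xi$ be the largest power of two that is at most $c_0(\eps/N)^5$, and set
\[
L=2\log_2(1/\xi),\qquad K=\lceil C_0\sqrt N L^4/\eps^2\rceil.
\]
Here we first choose a large absolute constant $C_0$ and then a small absolute constant $c_0$. The constants in $\lesssim$ depend on neither. Note that $L=O(\log(N/\eps))$ and $\sum_{t<n}1/(n-t)\le L$.

The tester works with a smoothed reference $q$. To sample from $q$, draw a point from $q^*$ and replace each coordinate, independently with probability $N\xi^2$, by a uniform symbol. Then $\TV(q,q^*)\le N^2\xi^2$. In every subcube, each value of each free coordinate has conditional $q$-probability at least $\xi^2=2^{-L}$.

\subsection{Paths and weights}

A \emph{feature} is a pair $u=(i,c)$ with $c\in\Sigma_i$, so there are $N$ features. A point $y$ \emph{has} $u$ if $y_i=c$, and $y_u$ is the indicator of this event. A feature is \emph{free} in $\rho$ if its coordinate is free. For a free feature $v$, let $\rho v$ be the subcube obtained by also fixing $v$. For free $u,v$, define
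\[
b_u=q(u\mid\rho),\qquad b_{u|v}=q(u\mid\rho v),\qquad \beta_{uv}=\frac{b_{u|v}}{b_u}=\beta_{vu}.
\]
We write $b_u(\rho)$ when the subcube matters, and also use this notation when $u$ is not free. Sums over features at a given subcube range over its free features. The symbol $\sum'$ denotes a sum over ordered pairs $(u,v)$ of free features on different coordinates. Let
\[
U_{uv}=\bigl(\sqrt{b_{u|v}}-\sqrt{b_u}\bigr)^2=b_u\bigl(\sqrt{\beta_{uv}}-1\bigr)^2,\qquad U=\psum U_{uv},\qquad \kappa=\sqrt{N+U}.
\]
For $x\in\rho$, define the weights
\[
w(x,\rho)=\max\Bigl\{0,\sum_{u,v:\,x_u=x_v=1}\ln\beta_{uv}\Bigr\},\qquad W(x,\rho)=\kappa^2+w(x,\rho).
\]
The last sum includes the terms $u=v$, for which $\beta_{uu}=1/b_u$.

\begin{definition}[Path]
Let $x\in\X$ and let $\pi$ be a permutation of $[n]$. Their path is $\X=\rho_0\supset\cdots\supset\rho_n=\{x\}$, where $\rho_t$ fixes coordinates $\pi(1),\dots,\pi(t)$ to their values in $x$. Step $t$ leads from $\rho_t$ to $\rho_{t+1}$.
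\begin{enumerate}
\item Step $t$ \emph{ends an $\eta$-climb} of a feature $u$ if $b_u(\rho_{t+1})>2\eta$ and there is $t_0\le t$ such that $b_u(\rho_{t_0})\le\eta$ and $b_u(\rho_{t'})\le2\eta$ for all $t_0\le t'\le t$.
\item The path is \emph{irregular} if $\sum_{t<n}U(\rho_t)/(n-t)>3NL^2$, or if some step $t$ fixes a feature $v$ with $b_v(\rho_t)<\xi$.
\end{enumerate}
\end{definition}

\subsection{Identity testing (For arbitrary references)}

The tester runs three kinds of \emph{probes}, each of which may \emph{fire}.
\begin{enumerate}
\item $\textsf{Collision}(\rho,k)$ makes $8L+1$ independent trials. A trial queries $\rho$ to get $y^1,\dots,y^k$ and computes
\[
Z=\frac1{k(k-1)}\sum_{r\ne r'}\sum_u\frac{(y^r_u-b_u)(y^{r'}_u-b_u)}{b_u}.
\]
The probe fires if $Z\ge8\kappa/k$ in a majority of the trials.
\item $\textsf{Frequency}(\rho,u,\alpha)$ makes $16L/\alpha$ queries to $\rho$. It fires if at least an $\alpha/2$ fraction of the answers have $u$.
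\item $\textsf{Alarm}$ makes no queries and always fires.
\end{enumerate}
The path of $(x,\pi)$ assigns rates to probes as follows. The numbers $k,\eta,\alpha$ are powers of two.
\begin{enumerate}
\item For all $t<n$ and $k\in[2,1/\xi]$, give $\textsf{Collision}(\rho_t,k)$ the rate $\dfrac{W(x,\rho_t)}{(n-t)Nk}$.
\item Suppose that $x$ has $u$ and that step $t$ ends an $\eta$-climb of $u$, with $\eta\in[\xi,1/4]$. For all $\rho\in\{\rho_t,\rho_{t+1}\}$ and $\alpha\in[\xi,1]$ with $b_u(\rho)\le\alpha/4$, give $\textsf{Frequency}(\rho,u,\alpha)$ the rate $\dfrac{\alpha}{N\eta}$.
\item If the path is irregular, give $\textsf{Alarm}$ the rate $1$.
\end{enumerate}
Rates given to the same probe are added. Let $\mu_x(\mathsf P)$ be the rate of probe $\mathsf P$, averaged over a uniform $\pi$. It can be computed from $x$ and $q$ without queries.

\begin{algorithm}[ht]
\caption{\textsf{AlgIdentity}}\label{alg:id}
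\begin{algorithmic}[1]
\State \textbf{Parameters}: $\xi$, $L$, $K$.
\State \textbf{Input}: $q^*$, $\eps$, and subcube access to $p$.
\State Draw $x^1,\dots,x^K$ from $p$.
\State Independently for each $j\in[K]$ and each probe $\mathsf P$, schedule $\mathrm{Poisson}(\mu_{x^j}(\mathsf P))$ copies of $\mathsf P$.
\State If the scheduled probes need more than $4000KL^3$ queries, \textbf{reject}.\label{line:cap}
\State Run all scheduled probes. \textbf{Reject} if any of them fires, and \textbf{accept} otherwise.
\end{algorithmic}
\end{algorithm}

Algorithm \ref{alg:id} has two rounds and makes $O(KL^3)$ queries. The next two theorems show that it is correct. Their proofs are in Appendix \ref{app:ub}.

\begin{theorem}\label{thm:complete}
If $p=q^*$, then Algorithm \ref{alg:id} accepts with probability at least $9/10$.
\end{theorem}

\begin{theorem}\label{thm:sound}
For any distribution $p$, let
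\[
V(x)=\sum_{\mathsf P}\mu_x(\mathsf P)\Pr[\mathsf P\text{ fires when run on }p],\qquad \gamma=\E_{x\sim p}\min\{1,V(x)\}.
\]
Then $\TV(p,q)^2\lesssim\sqrt N L^4(\gamma+\xi)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Theorem \ref{thm:complete}, it remains to consider $\TV(p,q^*)\ge\eps$. Then $\TV(p,q)\ge\eps/2$. We have $\xi\sqrt NL^4/\eps^2\le\xi^{3/5}L^4$, which is small when $c_0$ is small. So Theorem \ref{thm:sound} gives $\gamma\gtrsim\eps^2/(\sqrt NL^4)$.

We may ignore Line \ref{line:cap}, since it only adds rejections. Given $x^j$, the number of its probes that fire is Poisson with mean $V(x^j)$. Since $1-e^{-V}\ge\min\{1,V\}/2$, the algorithm accepts with probability at most $(1-\gamma/2)^K$. This is below $1/3$ for large $C_0$.
\end{proof}

\section{Lower bound}\label{sec:lb}

Theorem \ref{thm:lower} follows from the next statement, which is proved in Appendix \ref{app:lb}.

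\begin{theorem}\label{thm:lb}
Let $q^*$ be uniform on $\X$ and let $\eps\le1/12$. No algorithm making at most $\sqrt N/(288\eps^2)$ subcube queries is an identity tester for $(q^*,\eps)$, even if $p$ is promised to be a product distribution.
\end{theorem}

\appendix

\section{Additional Results and Proofs of Section \ref{sec:ub}}\label{app:ub}

A \emph{random path under $r$} is the path of $x\sim r$ and an independent uniform $\pi$. Stopping times refer to the history $\rho_0,\dots,\rho_t$. Given this history, $x$ has law $r(\cdot\mid\rho_t)$, and step $t$ fixes the free feature $v$ with probability $r(v\mid\rho_t)/(n-t)$.

We will use the following consequence of $\ln z\ge1-1/z$:
\begin{equation}\label{eq:log}
y\ln(y/z)\ge2y-2\sqrt{yz}=y-z+(\sqrt y-\sqrt z)^2.
\end{equation}
We also need the following simple fact.

\begin{claim}[No return]\label{claim:return}
Consider a random path under $r$, a feature $u$ and $\eta>0$. Given the history up to a stopping time $t$, the probability that $x$ has $u$ and that $r(u\mid\rho_{t'})\le\eta$ for some $t'\ge t$ is at most $\eta$.
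\end{claim}

\begin{proof}
Condition on the history up to the first such $t'$. Then $x$ has $u$ with probability $r(u\mid\rho_{t'})\le\eta$.
\end{proof}

\subsection{Accepting the reference}

\begin{lemma}[Correlation]\label{lem:corr}
In every subcube, $\sum_{u,v}b_ub_v(\beta_{uv}-1)^2\le4\kappa^2$ and $\E_{x\sim q(\cdot\mid\rho)}w(x,\rho)\le4\kappa^2$.
\end{lemma}

\begin{proof}
The pairs within a coordinate $i$ contribute $|\Sigma_i|-1$ to the first sum. For a pair on different coordinates,
\[
b_ub_v(\beta_{uv}-1)^2=U_{uv}\,b_v\bigl(\sqrt{\beta_{uv}}+1\bigr)^2\le2U_{uv}(b_{v|u}+b_v)\le4U_{uv}.
\]
This proves the first bound. Next, fix $x\in\rho$. The sum $\sum_{u,v}x_ux_v(\beta_{uv}-1)$ is the variance of $\sum_ux_uy_u/b_u$ for $y\sim q(\cdot\mid\rho)$, so it is nonnegative. Since $\ln\beta\le\beta-1$, it is at least $w(x,\rho)$. Its mean over $x\sim q(\cdot\mid\rho)$ is
\[
\sum_{u,v}b_ub_v\beta_{uv}(\beta_{uv}-1)=\sum_{u,v}b_ub_v(\beta_{uv}-1)^2.
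\]
Here we used that, for every free $u$ and every free coordinate $j$,
\begin{equation}\label{eq:center}
\sum_{v\text{ on }j}b_v(\beta_{uv}-1)=0.
\end{equation}
The second bound now follows from the first.
\end{proof}

\begin{lemma}[Budget]\label{lem:budget}
For a random path under $q$, the following hold.
\begin{enumerate}
\item $\E\sum_{t<n}W(x,\rho_t)/(n-t)\le10NL$.
\item The path is irregular with probability at most $2N\xi$.
\item For each $u$ and $\eta$, the expectation of $x_u$ times the number of steps that end an $\eta$-climb of $u$ is at most $2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $G(\rho)$ be $\sum_v\ln(1/b_v)$ plus $L$ times the number of features that are not free. Then $0\le G\le NL$. Suppose that the next step fixes coordinate $i$. The terms of the features on $i$ do not decrease. The term of any other free feature $v$ increases in expectation by
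\[
\sum_{u\text{ on }i}b_u\ln\frac{b_v}{b_{v|u}}=\sum_{u\text{ on }i}b_u\ln\frac{b_u}{b_{u|v}}\ge\sum_{u\text{ on }i}U_{uv},
\]
by \eqref{eq:log}. Averaging over $i$ shows that step $t$ increases $G$ by at least $U(\rho_t)/(n-t)$ in expectation. Hence, given any history up to time $t_0$,
\begin{equation}\label{eq:future}
\E\sum_{t_0\le t<n}\frac{U(\rho_t)}{n-t}\le NL.
\end{equation}
By Lemma \ref{lem:corr}, $\E[W\mid\rho]\le5(N+U)$, and the claim follows.

\item By \eqref{eq:future}, each term $U(\rho_t)/(n-t)$ is at most $NL$. Cut the sequence of terms into blocks, closing a block as soon as its sum exceeds $2NL$. Each block has sum at most $3NL$. By \eqref{eq:future} and Markov's inequality, each new block is closed with conditional probability at most $1/2$. A total above $3NL^2$ requires $L$ closed blocks, so it has probability at most $2^{-L}=\xi^2$. Also, when coordinate $i$ is fixed, its value has $b_v<\xi$ with probability at most $|\Sigma_i|\xi$. Sum over $i$.

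\item Let $A_j$ be the event that $x$ has $u$ and at least $j$ steps end an $\eta$-climb of $u$. Claim \ref{claim:return} gives $\Pr[A_1]\le\eta$. Just after the $j$-th such step, $x$ has $u$ with conditional probability more than $2\eta$. Another climb requires $b_u$ to return to $\eta$ or below. So Claim \ref{claim:return} gives $\Pr[A_{j+1}]\le\Pr[A_j]/2$. Sum over $j$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
First suppose that the algorithm is run on $q$. Each of $k,\eta,\alpha$ takes at most $L$ values. By Lemma \ref{lem:budget}, the collision probes of one sample $x^j$ need at most $L\cdot9L\cdot10L=90L^3$ queries in expectation. Its frequency probes need at most
\[
\sum_{\text{features}}\ \sum_\eta2\eta\cdot2\sum_\alpha\frac{\alpha}{N\eta}\cdot\frac{16L}{\alpha}\le64L^3.
\]
So Line \ref{line:cap} rejects with probability at most $154/4000<0.04$.

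In a collision trial, $\E Z=0$ and
\[
\Var\,Z=\frac2{k(k-1)}\sum_{u,v}b_ub_v(\beta_{uv}-1)^2\le\frac{16\kappa^2}{k^2}.
\]
Thus $Z\ge8\kappa/k$ has probability at most $1/4$. By Hoeffding's inequality, the probe fires with probability at most $e^{-L}\le\xi^2$. A scheduled frequency probe has $b_u\le\alpha/4$, so it satisfies the same bound by Chernoff's inequality. Including \textsf{Alarm}, the expected number of probes that fire is at most $K(154L^3\xi^2+2N\xi)$.

We now pass from $q$ to $q^*$. We have $U\le2nN\le N^2$ and $w\le n^2L$. Hence, for every $(x,\pi)$ and $t$, the sum of rate times number of queries over the probes at $\rho_t$ is $\lesssim NL^3+L^3/\xi\lesssim L^3/\xi$. For fixed $\pi$ and $t$, the triangle inequality gives
\[
\E_{x\sim q^*}\TV\bigl(q^*(\cdot\mid\rho_t),q(\cdot\mid\rho_t)\bigr)\le2\TV(q^*,q)\le2N^2\xi^2.
\]
Couple the samples $x^j$ in the two runs optimally. If they agree, schedule the same probes and couple each answer optimally. The runs differ with probability $\lesssim KN^3L^3\xi$.

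Altogether, the algorithm rejects $q^*$ with probability at most $0.04+O(KN^3L^3\xi)$. Since $KN^3L^3\xi\lesssim C_0\xi^{1/5}L^7$, this is at most $1/10$ for small $c_0$.
\end{proof}

\subsection{Rejecting far distributions}

This section proves Theorem \ref{thm:sound}. We may assume that $\gamma\le1/2$. We first remove the points on which $V$ is large. Let $\cH=\{x:p(x)>0,\ V(x)\ge1\}$ and $\tp=p(\cdot\mid\X\setminus\cH)$. Then
\begin{equation}\label{eq:trim}
p(\cH)\le\gamma,\qquad \tp\le2p,\qquad \E_{\tp}V\le2\gamma.
\end{equation}
From now on, paths are random under $\tp$ unless we say otherwise. Probes are still run on $p$.

Let $\delta(\rho)=p(\cH\mid\rho)$, with $\delta(\rho)=0$ if $p(\rho)=0$. Let $\delta_*=c/L$, where the small absolute constant $c$ is chosen in Lemma \ref{lem:main}. For small $c_0$ we have $\xi\le\delta_*$.

Fix a subcube $\rho$ with $\tp(\rho)>0$. Write
\[
a_u=\tp(u\mid\rho),\qquad P_{uv}=\tp(u\text{ and }v\mid\rho),\qquad a_{u|v}=P_{uv}/a_v,
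\]
with $a_{u|v}=0$ if $a_v=0$. We measure the distance between the marginals by
\[
h_u=(\sqrt{a_u}-\sqrt{b_u})^2,\qquad h=\sum_uh_u,\qquad s=\sum_ua_u\ln\frac{a_u}{b_u}.
\]
These satisfy
\begin{equation}\label{eq:hs}
h\le s\le9Lh,\qquad s\le NL,\qquad \kappa+h\le3N.
\end{equation}
Indeed, $h\le s$ follows from \eqref{eq:log}. The term $a_u\ln(a_u/b_u)-a_u+b_u$ is at most $(a_u-b_u)^2/b_u\le9h_u$ if $a_u\le4b_u$, and at most $La_u\le4Lh_u$ otherwise. The remaining bounds follow from $b_u\ge2^{-L}$, $h\le2n$ and $U\le N^2$.

The \emph{drift} of the potential $s$ is
\[
d=\sum_va_v\bigl(s(\rho v)-s(\rho)\bigr).
\]
Thus step $t$ changes $s$ by $d(\rho_t)/(n-t)$ in conditional expectation. We classify the free features as follows.
\begin{enumerate}
\item A feature $v$ is \emph{bad} if $b_v<\xi$ or $\delta(\rho v)>\delta_*$, and \emph{good} otherwise. Let $\lambda=\sum_{v\text{ bad}}a_v$.
\item Let $B=\{u:a_u>16b_u\}$. For $u\in B$ we have $a_u\le\frac{16}9h_u$.
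\item A pair $(u,v)$ of good features on different coordinates is a \emph{jump} if $a_{u|v}>256\max\{a_u,b_u\}$ and $a_{u|v}>64b_{u|v}$.
\end{enumerate}
Put $\tilde\beta_{uv}=\min\{\beta_{uv},4\}$ if $u\in B$ or $v\in B$, and $\tilde\beta_{uv}=\beta_{uv}$ otherwise. Finally, let
\[
\Pi_{uv}=\Bigl(\sqrt{P_{uv}}-\sqrt{a_ua_v\tilde\beta_{uv}}\Bigr)^2,\qquad \Pi=\psum\Pi_{uv},
\]
\[
J_1=\sum_{(u,v)\text{ jump}}P_{uv}\frac{a_{u|v}}{b_u},\qquad
J_2=\psum P_{uv}\,\mathbf 1\{u\in B,\ u\text{ good},\ \beta_{uv}>4\}.
\]
The quantity $\Pi$ measures the correlation of $\tp$ that $q$ does not explain. The first lemma shows that it drives the potential up.

\begin{lemma}[Drift]\label{lem:drift}
For an absolute constant $C$:
\begin{enumerate}
\item $d\ge-\E[w(x,\rho)\mid\rho]$.
\item $d\ge\Pi-CL\bigl(h(\kappa+h)+J_2+N\lambda\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For free coordinates $i\ne j$, let $\KL_i$ and $\KL_{ij}$ be the divergences of $\tp(\cdot\mid\rho)$ from $q(\cdot\mid\rho)$ on $\{i\}$ and on $\{i,j\}$. By the chain rule, fixing coordinate $j$ changes $s$ in expectation by $\sum_{i\ne j}(\KL_{ij}-\KL_j-\KL_i)-\KL_j$. Summing over $j$ gives
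\begin{equation}\label{eq:drift}
d=\psum P_{uv}\ln\frac{P_{uv}}{a_ua_v\beta_{uv}}-s.
\end{equation}
\begin{enumerate}
\item The sum $\sum'P_{uv}\ln(P_{uv}/(a_ua_v))$ is a sum of mutual informations, so it is nonnegative. Also $s\le\sum_ua_u\ln\beta_{uu}$. Hence $-d\le\sum'P_{uv}\ln\beta_{uv}+\sum_ua_u\ln\beta_{uu}\le\E[w\mid\rho]$.

\item Apply \eqref{eq:log} with $y=P_{uv}$ and $z=a_ua_v\tilde\beta_{uv}$. Since $\sum'P_{uv}=\sum'a_ua_v$, equation \eqref{eq:drift} gives
\[
d\ge\Pi-\psum a_ua_v(\tilde\beta_{uv}-1)-\psum P_{uv}\ln\frac{\beta_{uv}}{\tilde\beta_{uv}}-s.
\]
We have $s\le9Lh\kappa$ by \eqref{eq:hs}. Each logarithm in the last sum is at most $L$, and it vanishes unless $\beta_{uv}>4$ and $u$ or $v$ is in $B$. By symmetry, that sum is at most $2L(J_2+n\lambda)$.

To bound the middle sum, put $\Delta_u=a_u-b_u$ and write
\[
a_ua_v=\Delta_u\Delta_v+r_{uv},\qquad r_{uv}=a_ub_v+b_ua_v-b_ub_v.
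\]
By \eqref{eq:center}, $\sum'r_{uv}(\beta_{uv}-1)=0$. Moreover, $r_{uv}\ge0$ whenever $u$ or $v$ is in $B$. Hence $\sum'r_{uv}(\tilde\beta_{uv}-1)\le0$, and it remains to bound $\sum'\Delta_u\Delta_v(\tilde\beta_{uv}-1)$.

The pairs with $u,v\in B$ contribute at most $3(\sum_{u\in B}a_u)^2\lesssim h^2$. For the other pairs, use $\Delta_u^2\le2h_u(a_u+b_u)$. By Cauchy--Schwarz, they contribute at most
\[
2h\Bigl(\psum\mathbf 1\{u\notin B\text{ or }v\notin B\}(a_u+b_u)(a_v+b_v)(\tilde\beta_{uv}-1)^2\Bigr)^{1/2}.
\]
If $u,v\notin B$, the summand is at most $17^2b_ub_v(\beta_{uv}-1)^2$. If $u\notin B$ and $v\in B$, then $(\tilde\beta_{uv}-1)^2\le9(\sqrt{\beta_{uv}}-1)^2$, so the summand is $\lesssim U_{uv}$. In the symmetric case it is $\lesssim U_{vu}$. By Lemma \ref{lem:corr}, the display is $\lesssim h\kappa$.\qedhere
\end{enumerate}
\end{proof}

We next relate $\Pi$ to the variance of the collision statistic. For good $u$, let $\omega_u=1/b_u$ if $u\notin B$, and $\omega_u=16/a_u$ if $u\in B$. Then $\omega_u\le1/b_u$ and $\omega_u\le16/\max\{a_u,b_u\}$. Define
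\[
\sigma^2=\sum_{u,v\text{ good}}\omega_u\omega_v(P_{uv}-a_ua_v)^2.
\]

\begin{lemma}[Variance]\label{lem:var}
$\sigma^2\lesssim\kappa^2+h^2+\Pi+J_1$.
\end{lemma}

\begin{proof}
Terms with $a_ua_v=0$ vanish, and we omit them. The pairs within a coordinate $i$ contribute at most $256\sum_{u,v\text{ on }i}(P_{uv}-a_ua_v)^2/(a_ua_v)\le256|\Sigma_i|$. A pair on different coordinates contributes at most $256T_{uv}$, where
\[
T_{uv}=\frac{a_v(a_{u|v}-a_u)^2}{\max\{a_u,b_u\}}.
\]
There are three cases.
\begin{enumerate}
\item Suppose that $a_{u|v}\le256\max\{a_u,b_u\}$. Then
\[
T_{uv}\lesssim a_v\bigl(\sqrt{a_{u|v}}-\sqrt{a_u}\bigr)^2\le2\Pi_{uv}+2a_ua_v\Bigl(\sqrt{\tilde\beta_{uv}}-1\Bigr)^2.
\]
The last term is at most $32U_{uv}$ if $u\notin B$, and at most $32U_{vu}$ if $v\notin B$. If $u,v\in B$, it is at most $2a_ua_v\lesssim h_uh_v$.

\item Suppose that $256\max\{a_u,b_u\}<a_{u|v}\le64b_{u|v}$. Then $b_{u|v}>4b_u$, so $U_{uv}\ge b_{u|v}/4$. Hence
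\[
T_{uv}\le\frac{P_{uv}}{a_u}\,a_{u|v}\le a_{u|v}\le256U_{uv}.
\]

\item Otherwise $(u,v)$ is a jump, and $T_{uv}\le P_{uv}a_{u|v}/b_u$.
\end{enumerate}
Summing over all pairs proves the lemma.
\end{proof}

Let $g=g(\rho)$ be the largest value of $1/k$, over powers of two $k\in[2,1/\xi]$, for which $\textsf{Collision}(\rho,k)$ fires on $p$ with probability at least $1/2$. Put $g=0$ if there is no such $k$. Let $\bar g=g+\delta(\rho)+\xi$.

\begin{lemma}[Collision]\label{lem:coll}
If $\bar g<1/20$, then $h\lesssim\lambda+\bar g(\sigma+\kappa)$.
\end{lemma}

\begin{proof}
Let $C$ be a large absolute constant. We may assume that $h>C\lambda$. Let $k\ge2$ be the smallest power of two with $kh\ge C(\sigma+\kappa)$.

First consider a trial whose $k$ samples come from $\tp(\cdot\mid\rho)$. For two samples $y,y'$, the term of $Z$ for a feature $u$ is $y_uy'_u/b_u-y_u-y'_u+b_u$. Lowering the coefficient of $y_uy'_u$ can only decrease it. Hence
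\[
Z\ge Z_1+\sum_{u\text{ bad}}b_u-\frac2k\sum_{r=1}^k\sum_{u\text{ bad}}y^r_u,
\]
where $Z_1$ is the average over pairs of distinct samples of
\[
\sum_{u\text{ good}}(\omega_uy_uy'_u-y_u-y'_u+b_u).
\]
The mean of the last summand is $(a_u-b_u)^2/b_u$ if $u\notin B$, and $14a_u+b_u$ if $u\in B$. Both are at least $h_u$. For bad $u$ we have $b_u\ge h_u-a_u$. Thus $\E Z_1+\sum_{u\text{ bad}}b_u\ge h-\lambda$.

Let $z_u=\omega_ua_u-1$. After centering, the summand equals
\[
z_u(y_u-a_u)+z_u(y'_u-a_u)+\omega_u(y_u-a_u)(y'_u-a_u).
\]
The resulting linear and bilinear terms of $Z_1$ are uncorrelated, so
\[
\Var\,Z_1=\frac4k\Var\Bigl(\sum_{u\text{ good}}z_uy_u\Bigr)+\frac{2\sigma^2}{k(k-1)}.
\]
The covariance matrix of $(\sqrt{\omega_u}\,y_u)_{u\text{ good}}$ has Frobenius norm $\sigma$. Therefore the variance on the right is at most $\sigma\sum_{u\text{ good}}z_u^2/\omega_u$. Now $z_u^2/\omega_u$ equals $(a_u-b_u)^2/b_u$ if $u\notin B$, and $225a_u/16$ if $u\in B$. Both are at most $25h_u$. We obtain
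\[
\Var\,Z_1\le100\sigma h/k+4\sigma^2/k^2\le104h^2/C.
\]
The subtracted sum over bad features has mean $2\lambda<2h/C$. For large $C$, the inequalities of Markov and Chebyshev give $Z\ge h/2\ge8\kappa/k$ with probability at least $9/10$.

Sampling from $p(\cdot\mid\rho)$ instead changes this probability by at most $k\delta(\rho)$. So if $k\le1/\xi$ and $k\delta(\rho)\le1/10$, then $g\ge1/k$. In every case, $1/k\le10\bar g<1/2$. Thus $k>2$, and the minimality of $k$ gives $h<2C(\sigma+\kappa)/k\le20C\bar g(\sigma+\kappa)$.
\end{proof}

We can now bound the local discrepancy $h$ by the drift and the quantity
\[
\cE=g\,\E[W(x,\rho)\mid\rho]+(\delta(\rho)+\xi)\kappa^2+J_1+J_2+N\lambda.
\]

\begin{lemma}[Main]\label{lem:main}
For a sufficiently small absolute constant $c$ there is an absolute constant $C_1$ such that, whenever $\delta(\rho)\le\delta_*=c/L$,
\[
\min\{\sqrt N\,h,\ N\}\le d+C_1L\,\cE.
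\]
\end{lemma}

\begin{proof}
If $g>\delta_*$, the first part of Lemma \ref{lem:drift} gives
\[
N\le\kappa^2\le d+\E[W\mid\rho]\le d+(L/c)\,\cE.
\]
Now let $g\le\delta_*$, so that $\bar g\le3c/L<1/20$. Multiply the bound of Lemma \ref{lem:coll} by $\kappa+h$. By Lemma \ref{lem:var} and \eqref{eq:hs},
\[
h(\kappa+h)\lesssim N\lambda+\bar g(\kappa^2+h^2+\Pi+J_1).
\]
For small $c$, the term $\bar gh^2$ can be absorbed into the left side. The second part of Lemma \ref{lem:drift} then gives
\begin{align*}
\sqrt N\,h\le h(\kappa+h)&\le d-\Pi+(CL+1)\,h(\kappa+h)+CL(J_2+N\lambda)\\
&\le d-(1-C'L\bar g)\,\Pi+C'L(\bar g\kappa^2+J_1+J_2+N\lambda),
\end{align*}
where $C'$ does not depend on $c$. Take $c\le1/(3C')$, so that the term with $\Pi$ can be dropped. Since $W\ge\kappa^2$, the last bracket is at most $\cE$.
\end{proof}

It remains to sum this inequality along a path. We \emph{stop} the path at the first time $t\le n$ at which one of the following holds:
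\begin{enumerate}
\item $\delta(\rho_t)>\delta_*$.
\item $t\ge1$, and step $t-1$ fixed a feature $v$ with $b_v(\rho_{t-1})<\xi$.
\item $t<n$ and $\sum_{t'\le t}U(\rho_{t'})/(n-t')>3NL^2$.
\end{enumerate}
Let $\tau$ be this time, with $\tau=n$ if the path is never stopped. For a function $f$ of subcubes, write
\[
\langle f\rangle=\E\sum_{t<\tau}\frac{f(\rho_t)}{n-t}.
\]

\begin{lemma}[Charging]\label{lem:charge}
The path is stopped with probability $\lesssim L\gamma$, and $\langle\cE\rangle\lesssim NL^2(\gamma+\xi)$.
\end{lemma}

We first derive the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{thm:sound}]
Let $A=\E s(\rho_\tau)+C_1L\langle\cE\rangle$. Since $s(\rho_n)=0$ and $s\le NL$, Lemma \ref{lem:charge} gives $A\lesssim NL^3(\gamma+\xi)$.

Let $\nu$ be the first $t<\tau$ with $h(\rho_t)>\sqrt N$, and let $\nu=\tau$ if there is none. The process $s(\rho_t)-\sum_{t'<t}d(\rho_{t'})/(n-t')$ is a martingale. By Lemma \ref{lem:main}, we have $d\ge\sqrt Nh-C_1L\cE$ for $t<\nu$, and $d\ge-C_1L\cE$ for $\nu\le t<\tau$. Optional stopping and $s\ge0$ give
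\begin{align*}
\sqrt N\,\E\sum_{t<\nu}\frac{h(\rho_t)}{n-t}&\le\E s(\rho_\nu)+C_1L\,\E\sum_{t<\nu}\frac{\cE(\rho_t)}{n-t},\\
\E s(\rho_\nu)&\le\E s(\rho_\tau)+C_1L\,\E\sum_{\nu\le t<\tau}\frac{\cE(\rho_t)}{n-t}.
\end{align*}
So both left sides are at most $A$. On the event $\nu<\tau$ we have $s(\rho_\nu)\ge h(\rho_\nu)>\sqrt N$. Using \eqref{eq:hs} and Lemma \ref{lem:charge}, we conclude that
\[
\Pr[\nu<n]\lesssim\sqrt NL^3(\gamma+\xi),\qquad
S:=\E\sum_{t<\nu}\frac{s(\rho_t)}{n-t}\lesssim\sqrt NL^4(\gamma+\xi).
\]

Consider a hybrid path whose steps follow $\tp$ before time $\nu$ and follow $q$ from then on. Its law is within total variation $\Pr[\nu<n]$ of a random path under $\tp$. By the chain rule, its KL divergence from a random path under $q$ is $S$. Look at the endpoints of these paths. Pinsker's inequality and \eqref{eq:trim} give
\[
\TV(p,q)\le\gamma+\Pr[\nu<n]+\sqrt{S/2}.
\]
The first two terms are at most $1$, so squaring proves the theorem.
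\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:charge}]
We treat the terms of $\cE$ in turn. By Chernoff's inequality, $\textsf{Frequency}(\rho,u,\alpha)$ fires with probability at least $1/2$ whenever $p(u\mid\rho)\ge\alpha$.

\begin{enumerate}
\item \emph{Stopping, and the term $N\lambda$.} Under $p$, the process $\delta(\rho_t)$ is a nonnegative martingale with mean at most $\gamma$. By Doob's inequality and $\tp\le2p$, it exceeds $\delta_*$ under $\tp$ with probability at most $2\gamma/\delta_*$. The other two stopping conditions make the path irregular. Because of \textsf{Alarm}, this has probability at most $\E V\le2\gamma$. So the path is stopped with probability $\lesssim L\gamma$.

Next, $\langle\lambda\rangle$ is the expected number of steps $t<\tau$ that fix a bad feature. Such a step stops the path at time $t+1$. Hence $\langle\lambda\rangle\lesssim L\gamma$.

\item \emph{The term $g\,\E[W\mid\rho]$.} If $g(\rho_t)>0$, the probe $\textsf{Collision}(\rho_t,1/g)$ has rate $gW/((n-t)N)$ and fires with probability at least $1/2$. Therefore $\langle g\,\E[W\mid\rho]\rangle\le2N\,\E V\le4N\gamma$.

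\item \emph{The term $(\delta+\xi)\kappa^2$.} Every path satisfies $\sum_{t<\tau}\kappa(\rho_t)^2/(n-t)\le NL+3NL^2\le4NL^2$. So $\langle\xi\kappa^2\rangle\le4NL^2\xi$. By $\tp\le2p$ and the definition of $\delta$,
\[
\langle\delta\kappa^2\rangle\le2\,\E_p\Bigl[\mathbf 1\{x\in\cH\}\sum_{t<\tau}\frac{\kappa(\rho_t)^2}{n-t}\Bigr]\le8NL^2\gamma.
\]

\item \emph{The term $J_2$.} The quantity $\langle J_2\rangle$ is at most the expected number of pairs $(t,u)$ such that $t<\tau$, $x$ has $u$, the feature $u$ is good and in $B$ at $\rho_t$, and $b_u(\rho_{t+1})>4b_u(\rho_t)$.

For such a pair, let $\eta$ be the power of two with $b_u(\rho_t)\le\eta<2b_u(\rho_t)$. Then $\xi\le\eta<1/8$, and step $t$ ends an $\eta$-climb of $u$. Since $\delta(\rho_t)\le1/2$, we have $p(u\mid\rho_t)\ge a_u/2>8b_u>4\eta$. So $\textsf{Frequency}(\rho_t,u,4\eta)$ has rate at least $4/N$ and fires with probability at least $1/2$. Different pairs give different probes. Hence $\langle J_2\rangle\le(N/2)\,\E V\le N\gamma$.

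\item \emph{The term $J_1$.} Say that $u$ \emph{jumps} at a step $t<\tau$ if $x$ has $u$, the step fixes some $v$, and $(u,v)$ is a jump at $\rho_t$. Its \emph{size} is $a_{u|v}/b_u$. Then $\langle J_1\rangle$ is the expected total size of the jumps on the path.

Let $\alpha$ be the power of two with $a_{u|v}/8<\alpha\le a_{u|v}/4$. Call the jump \emph{lasting} if $p(u\mid\rho_{t'})>\alpha$ for all $t'\ge t+1$. Since $v$ is good, $\tp(\cdot\mid\rho_{t+1})\le2p(\cdot\mid\rho_{t+1})$. Condition on the history up to time $t+1$. Then $x$ has $u$ with probability $a_{u|v}$. By Claim \ref{claim:return} applied to $p$, the probability that $x$ has $u$ and the jump is not lasting is at most $2\alpha\le a_{u|v}/2$. So lasting jumps account for at least half of $\langle J_1\rangle$.

A path has at most one lasting jump with given $u$ and $\alpha$. To see this, suppose that $u$ jumps at a step $t'$ after a lasting jump with the same $\alpha$. As $u$ is good at $\rho_{t'}$, we have $a_u(\rho_{t'})\ge p(u\mid\rho_{t'})/2>\alpha/2$. But the definition of a jump requires $a_u(\rho_{t'})<8\alpha/256$, a contradiction.

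Now take a lasting jump at step $t$. Let $\eta$ be the power of two with $b_u(\rho_t)\le\eta<2b_u(\rho_t)$. Then $\xi\le\eta<\alpha/16$. Let $t_1\ge t$ be the first step with $b_u(\rho_{t_1+1})>2\eta$. It exists because $b_u(\rho_n)=1$, and it ends an $\eta$-climb of $u$. If $t_1>t$, put $\rho=\rho_{t_1}$, where $b_u(\rho)\le2\eta$. If $t_1=t$, put $\rho=\rho_{t+1}$, where $b_u(\rho)=b_{u|v}<a_{u|v}/64$. In both cases $b_u(\rho)\le\alpha/4$ and $p(u\mid\rho)>\alpha$. So $\textsf{Frequency}(\rho,u,\alpha)$ fires with probability at least $1/2$. Its rate is at least $\alpha/(N\eta)$, which is at least the size of the jump divided by $16N$.

Different lasting jumps give different probes. Hence $\langle J_1\rangle\le64N\,\E V\le128N\gamma$.
\end{enumerate}
Adding the five bounds completes the proof.
\end{proof}

\section{Proofs of Section \ref{sec:lb}}\label{app:lb}

\begin{theorem}[Restatement of Theorem \ref{thm:lb}]
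Let $q^*$ be uniform on $\X$ and let $\eps\le1/12$. No algorithm making at most $\sqrt N/(288\eps^2)$ subcube queries is an identity tester for $(q^*,\eps)$, even if $p$ is promised to be a product distribution.
\end{theorem}

\begin{proof}
We apply the perturbation of \cite{Pan08} in every coordinate. Let $m_i=|\Sigma_i|$, $\zeta=12\eps\le1$ and $\zeta_i=\zeta\sqrt{m_i/N}$. Form $\lfloor m_i/2\rfloor$ disjoint pairs of symbols in $\Sigma_i$. Let $z_i$ take the values $+1$ and $-1$ on each pair, in an independent random order, and the value $0$ on an unpaired symbol. Let $p_z$ be the product distribution with marginals $(1+\zeta_iz_i(\cdot))/m_i$.

We first check that every $p_z$ is far from $q^*$. Let $Y(x)=\sum_i\zeta_iz_i(x_i)$. Then $\E_{q^*}Y=0$, $\E_{p_z}Y\ge2\zeta^2/3$ and $\E_{q^*}Y^4\le3\zeta^4$. Also $\chi^2(p_z\|q^*)\le e^{\zeta^2}-1\le2\zeta^2$. Two applications of Cauchy--Schwarz give
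\[
\frac49\zeta^4\le\|p_z-q^*\|_1\sum_x|p_z(x)-q^*(x)|\,Y(x)^2\le\|p_z-q^*\|_1\sqrt6\,\zeta^3.
\]
Hence $\TV(p_z,q^*)\ge2\zeta/(9\sqrt6)>\eps$.

For a product distribution, a subcube query can be simulated by drawing an ordinary sample and overwriting the fixed coordinates. So it suffices to consider $k\le\sqrt N/(2\zeta^2)$ ordinary samples. Let $\mathcal M=\E_z\,p_z^{\otimes k}$. For each $i$, let $R_i$ be an independent sum of $\lfloor m_i/2\rfloor$ independent uniform signs. Expanding over two independent copies of $z$, we get
\[
1+\chi^2\bigl(\mathcal M\,\|\,(q^*)^{\otimes k}\bigr)=\prod_i\E\Bigl(1+\frac{2\zeta_i^2}{m_i}R_i\Bigr)^k\le\exp\Bigl(k^2\sum_i\frac{\zeta_i^4}{m_i}\Bigr)=\exp\Bigl(\frac{k^2\zeta^4}N\Bigr)\le e^{1/4}.
\]
Thus $\TV(\mathcal M,(q^*)^{\otimes k})\le\frac12\sqrt{e^{1/4}-1}<1/3$. An identity tester would distinguish these two laws with advantage at least $1/3$.
\end{proof}

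\end{document}
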